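\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Cl}{\mathbf{Cl}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}

\title{Quantum finite automata and closures of matrix groups:\\ a polynomial time construction}
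\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Zariski closure of a finitely generated group of rational matrices can be constructed in deterministic polynomial time: the algorithm returns its Lie algebra and an existential formula defining the whole group. Explicit equations follow in singly exponential time, where the best published bound is a tower of ten exponentials. As a consequence, deciding whether a measure once quantum automaton accepts some word with strict threshold is complete for the existential theory of the reals, hence in PSPACE. The same holds if the word must belong to a given linear context-free or bounded semilinear language. For arbitrary context-free languages the problem is NEXP-hard and in EXPSPACE.
\end{abstract}

\section{Introduction}

The measure once quantum automata of Moore and Crutchfield \cite{MC} have a decidable emptiness problem when the threshold is strict. This was discovered by Blondel, Jeandel, Koiran and Portier \cite{BJKP}. Bertoni, Choffrut and D'Alessandro \cite{BCD} then proved that decidability persists when the words are restricted to a linear context-free language or to a bounded semilinear language. Both procedures enumerate formulas which eventually define the closure of a group of matrices. They stop because of Hilbert's basis theorem, and they give no indication of how hard the problems are.

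Here we show that the right formula can be written down directly, in polynomial time, and that this holds for every finitely generated group of rational matrices, orthogonal or not. The exact complexity of the above problems follows.

Let us fix the terminology. A \emph{quantum automaton} $\cQ=(s,\varphi,P,\lambda)$ over a finite alphabet $\Sigma$ consists of a unit row vector $s\in\R^n$, a morphism $\varphi$ from $\Sigma^*$ to the orthogonal group $O_n$, an orthogonal projection $P$ and a threshold $\lambda\ge 0$. All these data are assumed rational and written in binary. The accepted language is
$$|\cQ_>|=\{w\in\Sigma^*\mid \|s\varphi(w)P\|>\lambda\}.$$
For a family $\mathcal L$ of languages, the problem of \cite{BCD}, put in existential form, is the following.

\medskip
\noindent{\sc $(L,Q)$ Intersection}

\smallskip
\noindent{\sc Input}: a language $L\in\mathcal L$ and a quantum automaton $\cQ$.

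\smallskip
\noindent{\sc Question}: is $L\cap|\cQ_>|$ nonempty?
\medskip

Behind it lies a problem of independent interest, which is also the main subroutine in the computation of the polynomial invariants of affine programs \cite{HOPW}.

\medskip
\noindent{\sc Group Closure}

\smallskip
\noindent{\sc Input}: a finite set $E\subseteq\GL_n(\Q)$, where $n$ is not fixed.

\smallskip
\noindent{\sc Output}: a description of the Zariski closure $G$ of the group $\langle E\rangle$.
\medskip

Derksen, Jeandel and Koiran \cite{DJK} gave the first algorithm for this problem, with no time bound. Nosan, Pouly, Schmitz, Shirmohammadi and Worrell computed the ideal of $G$ in elementary time. In the corrected version of \cite{NPSSW} the bound is tenfold exponential, and sevenfold for orthogonal matrices; we know of no better published bound. De Graaf \cite{dG} represents $G$ by its Lie algebra and a list of its components, of which there may be exponentially many. Efficient algorithms were known for particular questions on $G$: finiteness \cite{BBR}, virtual solvability \cite{Beals}, and density in groups such as $\mathrm{SL}_n$ \cite{Rivin}. The distance between the upper and lower bounds for the associated orbit closure problems is pointed out as an open problem in \cite{AKSVW}.

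Our main result (Theorem~\ref{th:main}) is a deterministic polynomial time algorithm which outputs the Lie algebra of $G$ and an existential formula defining $G$. If equations without auxiliary variables are wanted, then exponential degree is unavoidable, and we obtain them in exponential time (Corollary~\ref{cor:equations}). We deduce that $(L,Q)$ {\sc Intersection} is $\exists\R$-complete for the free monoid, for bounded semilinear languages and for linear context-free languages (Theorem~\ref{th:qfa}). Here $\exists\R$ is the class of problems reducible in polynomial time to the existential theory of the reals; it lies between NP and PSPACE \cite{Canny}.

The algorithm never lists the components of $G$, and it does not search for invariant polynomials. It finds three parts of the Lie algebra separately, each in a representation of polynomial dimension. The semisimple part is recovered from one element of infinite order for each isotypic component of the space of matrices. The central torus is recovered from a determinant, which is a cocycle on $\langle E\rangle$. The unipotent radical can be read off the generators once a Levi subgroup has been made block diagonal, and the required change of basis is the solution of a triangular system of equations.

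In the last section we turn to arbitrary context-free grammars, the case left open in \cite{BCD,BDP}. There the problem is NEXP-hard, so the restriction to linear grammars cannot be dropped from our polynomial time construction. The main result still gives an EXPSPACE upper bound.

\section{Preliminaries}

All algorithms are deterministic, and time is counted in bit operations. The norm of a matrix is the Euclidean norm of its entries. Generating sets are assumed nonempty and closed under inversion. A \emph{word} over $E$ is identified with the corresponding product.

\subsection{Topology}

We write $\Cl(X)$ for the Euclidean closure of a set $X$. For a subgroup $\Gamma$ of $\GL_n(\Q)$ we write $\overline\Gamma$ for its Zariski closure in $\GL_n(\C)$. A continuous map on a compact set commutes with $\Cl$. The closure of a monoid of orthogonal matrices is a compact group, and compact groups of real matrices are algebraic sets (see \cite{BJKP,OV}). Hence, for a set $E$ of rational orthogonal matrices,
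\begin{equation}\label{eq:compact}
\Cl(E^*)=\Cl(\langle E\rangle)=\overline{\langle E\rangle}\cap\R^{n\times n}.
\end{equation}

\subsection{Algebraic groups}

Let $G=\overline\Gamma$, with identity component $G^0$. Since $G$ is defined over $\Q$, its Lie algebra is the complex span $\fg_\C$ of a subspace $\fg\subseteq\Q^{n\times n}$, which we denote by $\Lie(\Gamma)$. It is zero if and only if $\Gamma$ is finite. We call $\Gamma$ \emph{completely reducible} if $\Q^n$ is a semisimple $\Gamma$-module. We use the following classical facts \cite{Borel,Mostow,OV}.

\begin{itemize}
\item[(G1)] We have $G=\Gamma G^0$, and subgroups of finite index in $\Gamma$ have the same Lie algebra as $\Gamma$. A morphism $\rho$ of algebraic groups maps $G$ onto the closure of $\rho(\Gamma)$, whose Lie algebra is $d\rho(\fg_\C)$. In algebraic representations of $G$, $\Gamma$-stable subspaces are $\fg$-stable, and $\Gamma$-equivariant linear maps are $\fg$-equivariant.
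\item[(G2)] If $\Gamma$ is completely reducible, then $G$ is reductive. All algebraic representations of $G$ and of $G^0$ are then semisimple, and $\fg=\fz\oplus\fs$, where $\fz$ is the center and $\fs=[\fg,\fg]$.
\item[(G3)] $G$ is the semidirect product of its unipotent radical and a closed reductive subgroup (Mostow's theorem).
\item[(G4)] The maps $\exp$ and $\log$ put the Lie algebras of strictly upper triangular matrices in bijection with the closed groups of upper unitriangular matrices. These groups are connected.
\item[(G5)] $G$ and $\fg$ contain the Jordan components of their elements. A closed group of diagonal matrices is defined by equations $\prod x_i^{a_i}=1$ with $a_i\in\Z$, and its Lie algebra by the corresponding equations $\sum a_ix_i=0$.
\end{itemize}

The next lemma is the usual argument on congruence subgroups, which goes back to Minkowski.

\begin{lemma}\label{le:components}
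Let $p$ be an odd prime dividing no denominator of an entry of an element of $\Gamma$. Then $|G/G^0|\le p^{n^2}$.
\end{lemma}

\begin{proof}
It suffices to show that every $\gamma\in\Gamma$ congruent to $I$ modulo $p$ lies in $G^0$. Its eigenvalues $\xi_i$ lie in the multiplicative group $\{\xi\in\overline{\Q}_p\mid |\xi-1|_p\le 1/p\}$. This group is torsion free, since a root of unity $\zeta\neq1$ satisfies $|\zeta-1|_p\ge p^{-1/(p-1)}$. Hence the quotient of $\Z^n$ by the lattice of multiplicative relations between the $\xi_i$ is torsion free. By (G5), the semisimple part of $\gamma$ lies in a torus contained in $G$. The unipotent part lies in $G^0$ by (G4).
\end{proof}

When $\Gamma=\langle E\rangle$, the least such $p$ is polynomial in the size of $E$.

\subsection{Effectiveness issues}

\begin{definition}
An \emph{existential formula} over $\C$ has the form $\exists Y\,\psi(X,Y)$, where $X,Y$ are tuples of variables and $\psi$ is a Boolean combination of equations of degree at most two with rational coefficients. Over $\R$, inequalities are allowed as well.
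\end{definition}

Products of many matrices, inverses, and powers with binary exponents have short existential definitions, obtained by naming the intermediate results. A formula over $\C$ becomes a formula over $\R$ by separating real and imaginary parts.

The following tasks are known to take polynomial time.

\begin{itemize}
\item[(E1)] Finding the least subspace which contains given vectors and is stable under given matrices. One keeps a basis made of images of the given vectors under products of length less than the dimension. In particular, the \emph{enveloping algebra} of $\langle E\rangle$, that is, its linear span over $\Q$, has a computable basis of short words containing $I$.
\item[(E2)] Finding the radical $J$ of an algebra of rational matrices, which is the kernel of the form $\tr(xy)$, and the primitive central idempotents of a semisimple one \cite{FR}. This yields the isotypic components of a semisimple module. The flag $(J^i\Q^n)_i$ yields a basis in which $\langle E\rangle$ is block upper triangular and its block diagonal part is completely reducible (see \cite[Section 3.1]{AGLSW}).
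\item[(E3)] Computing Jordan decompositions, writing a commutative semisimple algebra as a product of number fields \cite{LS}, and factoring polynomials over a number field \cite{Lenstra}.
\item[(E4)] Given a number field $K$ and $\beta_1,\dots,\beta_m\in K^\times$, finding a basis of the lattice $\{a\in\Z^m\mid\prod\beta_i^{a_i}=1\}$. This is Ge's theorem \cite{Ge}; see also \cite{LS}.
\end{itemize}

The next lemma replaces averaging over a group by a short finite sum.

\begin{lemma}\label{le:average}
Let $W$ be a semisimple $\langle E\rangle$-module over $\Q$, given by the matrices of the generators. One can compute in polynomial time words $w_i$ and rationals $a_i$ with $\sum a_i=1$ such that $R=\sum a_iw_i$ acts on $W$ as the equivariant projection onto the fixed vectors.
\end{lemma}

\begin{proof}
Add a trivial summand $\Q$ to $W$. The projection of $W\oplus\Q$ onto its trivial isotypic component is a central idempotent of the enveloping algebra. Express it in the basis given by (E1). The added summand forces $\sum a_i=1$.
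\end{proof}

\subsection{Commutative groups}

An algebraic number is given by its minimal polynomial and an isolating approximation. For a commutative ring $F$ we write the $\Q$-vector space $F^\times\otimes\Q$ additively.

The eigenvalues of a matrix may generate a field of exponential degree, so (E4) does not apply to them directly. Combot \cite{Combot} showed that the relations between the roots of a polynomial can nevertheless be found in polynomial time. We include a proof of the version that we need.

\begin{lemma}\label{le:relations}
Given algebraic numbers $\alpha_1,\dots,\alpha_m$, one can compute in polynomial time the space of their $\Q$-linear relations in $\C$. If they are nonzero, the same holds for their relations in $\C^\times\otimes\Q$.
\end{lemma}

\begin{proof}
Let $\Omega$ be a finite Galois extension of $\Q$ containing the $\alpha_i$. Let $M$ be the span of their conjugates in $\Omega$, respectively in $\Omega^\times\otimes\Q$. Equip $M$ with a Galois invariant scalar product. Put $K_j=\Q(\alpha_j)$, and let $\pi_j$ be the average over $\mathrm{Gal}(\Omega/K_j)$. It is an orthogonal projection which fixes $\alpha_j$. If $x=\sum a_i\alpha_i$ satisfies $\pi_jx=0$ for all $j$, then $x$ is orthogonal to every $\alpha_j$, hence to itself. Therefore
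$$\sum_i a_i\alpha_i=0\quad\Longleftrightarrow\quad\sum_i a_i\pi_j(\alpha_i)=0\ \text{ for all }j.$$
By (E3) we can find the minimal polynomial $X^d+c_1X^{d-1}+\dots+c_d$ of $\alpha_i$ over $K_j$, selecting the right factor numerically. Then $\pi_j(\alpha_i)$ is $-c_1/d$ in the first case, and $c_d\otimes\frac1d$ in the second. So the $j$th condition involves only the field $K_j$. It is solved by linear algebra, respectively by (E4). The field $\Omega$ is never computed.
\end{proof}

\begin{lemma}\label{le:torus}
Let $F\subseteq\Q^{n\times n}$ be a commutative semisimple algebra containing $I$, and let $\Lambda$ be a subgroup of $F^\times$. Suppose we are given a spanning set of $\Lambda\otimes\Q\subseteq F^\times\otimes\Q$, whose members are written as formal rational combinations of elements of $F^\times$. Then $\Lie(\Lambda)$ is computable in polynomial time.
\end{lemma}

\begin{proof}
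The homomorphisms $\sigma_1,\dots,\sigma_r:F\to\C$ identify $(F\otimes\C)^\times$ with $(\C^\times)^r$. Let $\mathcal R$ be the space of all $a\in\Q^r$ such that $\sum a_j\sigma_j(v)=0$ in $\C^\times\otimes\Q$ for every $v$ in the spanning set. By (G5),
$$\Lie(\Lambda)=\Big\{y\in F\ \Big|\ \sum_j a_j\sigma_j(y)=0\text{ in $\C$ for all }a\in\mathcal R\Big\}.$$
We obtain $\mathcal R$ by applying Lemma~\ref{le:relations} to the numbers $\sigma_j(x)$, where $x$ runs over the elements of $F^\times$ occurring in the input. We then apply it to the numbers $\sigma_j(b)$, where $b$ runs over a basis of $F$. This turns the conditions on $y$ into rational linear equations.
\end{proof}

\begin{corollary}\label{cor:cyclic}
Given $\gamma\in\GL_n(\Q)$ of infinite order, one can compute a nonzero element of $\Lie(\langle\gamma\rangle)$ in polynomial time.
\end{corollary}

\begin{proof}
If the unipotent part of $\gamma$ is not $I$, take its logarithm. Otherwise apply Lemma~\ref{le:torus} with $F=\Q[\gamma]$.
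\end{proof}

\section{Finitely generated groups of matrices}

Throughout this section $\Gamma=\langle E\rangle$, $G=\overline\Gamma$ and $\fg=\Lie(\Gamma)$. Our aim is to compute $\fg$.

\subsection{Elements of infinite order}

Babai, Beals and Rockmore \cite{BBR} decide finiteness in polynomial time. We need in addition an element of infinite order. Such an element is recognized through traces, as in Burnside's classical argument. To find one, we simulate a random walk of exponential length, keeping track of its second moments only.

\begin{proposition}\label{pr:infinite}
If $\Gamma$ is completely reducible, one can in polynomial time either establish that $\Gamma$ is finite or compute a matrix of infinite order in $\Gamma$.
\end{proposition}

\begin{proof}
Let $b_1=I,b_2,\dots,b_m$ be a basis of words of the enveloping algebra. As the radical is zero, $\tau(x)=(\tr(xb_i))_i$ is a linear bijection from this algebra onto $\Q^m$. Call $x\in\Gamma$ \emph{tame} if $\tau(x)\in\{-n,\dots,n\}^m$. The trace of a rational matrix of finite order lies in $\{-n,\dots,n\}$. So if $x$ is not tame, one of the matrices $xb_i$ is seen to have infinite order.

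The algorithm tests the $b_i$, the generators and every product formed below, and it stops as soon as one of them is not tame. Tame elements have polynomial size, and from $\tau^{-1}$ we compute an integer $B$ which bounds their norms. We describe two phases and show that $\Gamma$ is finite if both are completed.

\smallskip
\emph{First phase.} Start with $Y=\{b_1,\dots,b_m\}$. While some $ey$, with $e\in E$ and $y\in Y$, lies outside the lattice $\Z Y$, add it to $Y$. The index of $\tau(\Z Y)$ in $\Z^m$ is initially at most $(mn)^m$, and each step divides it by at least two. At the end $\Gamma\subseteq\Z Y$, so $\tau(\Gamma)\subseteq\Z^m$. Since $|\tr(xb_i)|\le B\|x\|$, we get
\begin{equation}\label{eq:count}
|\{x\in\Gamma\mid\|x\|\le r\}|\le(2Br+1)^m .
\end{equation}

\emph{Second phase.} Put $k=|E|$ and $\delta=\frac12(4nB^2+1)^{-m}$. Let $T$ and then $q$ be the least integers such that
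$$\ell:=2^T>32k\delta^{-4},\qquad \eta:=2(n^4+1)2^{-q}B^2\le(4B^2)^{-T}.$$
Both are polynomially bounded. For a finitely supported probability measure $\nu$ on $\Gamma$, put $\hat\nu=\sum_x\nu(x)\,x\otimes x$. This map takes convolution to matrix product. Let $\mu$ be the average of the point mass at $I$ and the uniform measure on $E$.

Set $\nu_0=\mu$. For $t<T$, construct $\nu_{t+1}$ as follows. Form $\nu_t*\nu_t$ and test its support. By Carath\'eodory's theorem, some probability measure on at most $n^4+1$ points of this support has the same matrix $\hat\nu_t^{\,2}$. We find one as a vertex of a polytope, by linear programming. Round all its weights but one down to multiples of $2^{-q}$, and adjust the last so that the total is one. All data have polynomial size, and
$$\|\hat\nu_t\|\le B^2,\qquad\|\hat\nu_{t+1}-\hat\nu_t^{\,2}\|\le\eta .$$
The errors $\epsilon_t=\|\hat\nu_t-\hat\mu^{2^t}\|$ satisfy $\epsilon_0=0$ and $\epsilon_{t+1}\le\eta+\epsilon_t(2B^2+\epsilon_t)$. By induction, $\epsilon_t\le\eta(4B^2)^t\le1$ for $t\le T$. Hence $\|\hat\mu^\ell\|\le2B^2$.

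\smallskip
\emph{Conclusion.} Let $f=\mu^{*\ell}$. We have $\|x\|^2=u^T(x\otimes x)u$, where $u$ is the identity matrix written as a vector. Thus $\sum_xf(x)\|x\|^2\le2nB^2$, and at least half of the mass of $f$ lies on elements of norm at most $2nB$. By (\ref{eq:count}), $f(x_0)\ge\delta$ for some $x_0$.

We finish with a standard estimate on random walks. Right convolution by $\mu$ is a self-adjoint operator $M$ on the square summable functions on $\Gamma$, with spectrum in $[0,1]$. Therefore
$$\frac1{4k}\sum_{x\in\Gamma,\,e\in E}(f(x)-f(xe))^2=\langle(1-M)f,f\rangle\le\max_{0\le z\le1}(1-z)z^{2\ell}\le\frac1{2\ell}.$$
So $f$ varies by at most $\theta=\sqrt{2k/\ell}$ along an edge of the Cayley graph. If $\Gamma$ were infinite, an infinite simple path would start at $x_0$, and $f\ge\delta/2$ would hold on at least $\delta/(2\theta)$ of its vertices. This would give $\delta^2\le4\theta$, that is, $\ell\le32k\delta^{-4}$, a contradiction.
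\end{proof}

\subsection{Completely reducible groups}

In this subsection $\Gamma$ is completely reducible, so that $\fg=\fz\oplus\fs$. Let $C$ be the algebra of rational matrices commuting with $\fg$.

\begin{proposition}\label{pr:semisimple}
Both $C$ and $\fs$ are computable in polynomial time.
\end{proposition}

\begin{proof}
Let $\Gamma$ act on $\Q^{n\times n}$ by conjugation. This module is semisimple by (G2). Compute its isotypic components $W_j$, and let $\Gamma_j$ be the image of $\Gamma$ in $\GL(W_j)$. By (G1), $\Lie(\Gamma_j)$ consists of the restrictions to $W_j$ of the maps $\ad y=[y,\cdot\,]$ with $y\in\fg$. We use the following observation.

\begin{quote}
$(*)$ If a submodule of $\fg$ commutes with one nonzero element of $W_j$, then it commutes with all of $W_j$.
\end{quote}

\noindent Indeed, its centralizer in $W_j$ is a nonzero submodule, so it contains a simple one. The module $W_j$ is a sum of copies of this simple module, and the isomorphisms between them are $\fg$-equivariant.

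Proposition~\ref{pr:infinite} tells us which $\Gamma_j$ are finite. These are exactly the indices for which $\fg$ commutes with $W_j$. By $(*)$, the submodule $C$ is the sum of these $W_j$. Put $\fg_j=\fg\cap W_j$, so that $\fg=\bigoplus\fg_j$. Since $\fz=\fg\cap C$ and $\fs$ is a complementary submodule, $\fs$ is the sum of the $\fg_j$ for which $\Gamma_j$ is infinite.

Fix such an index $j$. Proposition~\ref{pr:infinite} and Corollary~\ref{cor:cyclic} provide a nonzero $D\in\Lie(\Gamma_j)$. Consider the linear system in the unknown $x$:
\begin{equation}\label{eq:inner}
x\in W_j,\qquad [x,w]=D(w)\quad\text{for all }w\in W_j .
\end{equation}
We claim that it has no solution if $\fg_j=0$, and that otherwise it has a unique solution, which generates the module $\fg_j$. By (E1), this will prove the proposition.

Suppose $\fg_j=0$. The map $x\mapsto(\ad x)|_{W_j}$ from $\Q^{n\times n}$ to $\mathrm{Hom}(W_j,\Q^{n\times n})$ is equivariant. The modules $W_j$ and $\fg$ have no common simple constituent, so their images meet only in zero. As $D$ is a nonzero element of the image of $\fg$, there is no solution.

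Suppose $\fg_j\ne0$. Choose a simple submodule $\fa\subseteq\fg_j$ and a submodule $\fc$ with $\fg=\fa\oplus\fc$. Both are ideals, so $[\fa,\fc]=0$. By $(*)$, $\fc$ commutes with $W_j$. Hence (\ref{eq:inner}) has a solution in $\fa$, necessarily nonzero. In particular $\fa$ does not commute with $W_j$, and by $(*)$ it commutes with no nonzero element of $W_j$. The difference of two solutions commutes with $\fa$, so the solution is unique. For the same reason $\fc\cap W_j=0$, so that $\fg_j=\fa$ is simple.
\end{proof}

\begin{proposition}\label{pr:center}
The center $\fz$ is computable in polynomial time.
\end{proposition}

\begin{proof}
The algebra $C$ is the centralizer of $G^0$, so it is semisimple. Its center $F$ is a product of number fields $F_i$. It contains $\fz$ and commutes with $\fg$. Write $\Q^n=\bigoplus V_i$, where $V_i$ is a vector space of dimension $d_i\geq 1$ over $F_i$. An $F$-linear map has a determinant $\det_F$ and a trace $\tr_F$ in $F$, taken separately on each $V_i$.

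The group $\Gamma$ acts on $F$ by conjugation. Since $F$ has finitely many automorphisms, the kernel $\Gamma_0$ of this action has finite index. The differential of $\det_F$ is $\tr_F$, which vanishes on $\fs$ and multiplies $\fz$ by the unit $d=(d_i)_i$ of $F$. By (G1),
$$\Lie(\Lambda)=d\,\fz,\qquad\text{where }\Lambda={\det}_F(\Gamma_0).$$
By Lemma~\ref{le:torus} it suffices to compute a spanning set of $M_0=\Lambda\otimes\Q$. The index of $\Gamma_0$ may be exponential, so we do this without computing generators of $\Gamma_0$.

Choose an $F_i$-basis $(b_{i,r})_r$ of each $V_i$. For $g\in\Gamma$ define a $\Q$-linear map $g^\natural$ by
$$g^\natural(f\,b_{i,r})=(gfg^{-1})\,b_{i',r}\qquad(f\in F_i,\ gV_i=V_{i'}).$$
Then $g\mapsto g^\natural$ is a homomorphism, trivial on $\Gamma_0$, and $g^\natural$ acts on $F$ as $g$ does. Put $c(g)=\det_F(g(g^\natural)^{-1})$. This function extends $\det_F$ from $\Gamma_0$ to $\Gamma$, and in $F^\times\otimes\Q$ it satisfies
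\begin{equation}\label{eq:cocycle}
c(gh)=c(g)+g\cdot c(h).
\end{equation}

Write each $c(e)$, for $e\in E$, as a product of elements of $F^\times$ with at most one coordinate different from $1$. Let $O$ be the union of the $\Gamma$-orbits of these elements. Each orbit has at most $\dim F\le n$ elements, because this number bounds the number of isomorphisms from one factor of $F$ onto the various factors. So $O$ is computable. Its span $M$ in $F^\times\otimes\Q$ contains $c(\Gamma)$ and is a quotient of the semisimple permutation module $\Q^O$. We compute with elements of $M$ through representatives in $\Q^O$.

Let $R=\sum a_iw_i$ be given by Lemma~\ref{le:average} for $\Q^O$. Using (\ref{eq:cocycle}), compute $v=\sum a_ic(w_i)$, and put
$$c'(g)=c(g)+g\cdot v-v .$$
We claim that $M_0$ equals the submodule $M'$ generated by the $c'(e)$, $e\in E$, for which (E1) gives a spanning set.

The function $c'$ also satisfies (\ref{eq:cocycle}), so $c'(\Gamma)\subseteq M'$. It agrees with $c$ on $\Gamma_0$, whence $M_0\subseteq M'$. Conversely, $M_0$ is a submodule, since $c(ghg^{-1})=g\cdot c(h)$ for $h\in\Gamma_0$. Modulo $M_0$, the function $c$ factors through the finite group $\Gamma/\Gamma_0$. Averaging (\ref{eq:cocycle}) over $h$ gives $u\in M$ with $c(g)\equiv g\cdot u-u$ for all $g$. Then $v\equiv Ru-u$, and so $c'(g)\equiv g\cdot Ru-Ru=0$. Thus $M'\subseteq M_0$.
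\end{proof}

\subsection{The unipotent radical}

Now let $\Gamma$ be arbitrary. By (E2) we may assume that it is block upper triangular and that $\pi(\Gamma)$ is completely reducible, where $\pi$ takes the block diagonal part. The group $H=\pi(G)$ is reductive, and we already know how to compute its Lie algebra. It need not be contained in $G$. We look for a change of basis after which it is.

Give the entries of the block in position $(i,j)$ the \emph{weight} $j-i$. Let $\fn_r$ be the space of complex matrices whose nonzero entries all have weight at least $r$. Put $N_r=I+\fn_r$ for $r\geq1$, and note that $\fn_n=0$. For $y\in N_1$ and $x\in\fn_r$ we have
\begin{equation}\label{eq:log}
\log((I+x)y)\equiv\log(y(I+x))\equiv\log y+x\pmod{\fn_{r+1}}.
\end{equation}

Let $\Gamma$ act on the rational points of $\fn_1$ through conjugation by $\pi(\Gamma)$, and apply Lemma~\ref{le:average}. We obtain words $w_i$ and rationals $a_i$ of sum one such that, with $h_i=\pi(w_i)$, the map $R(x)=\sum a_ih_ixh_i^{-1}$ projects $\fn_1$ onto its elements commuting with $H$. This map preserves weights. For $u\in N_1$ define
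$$\Phi(u)=(1-R)\sum_ia_i\log\big(u^{-1}w_iu\,h_i^{-1}\big).$$

\begin{lemma}\label{le:levi}
If $\Phi(u)=0$, then $H\subseteq u^{-1}Gu$.
\end{lemma}

\begin{proof}
Conjugating $G$ and the $w_i$ by $u$ changes neither $H$ nor $R$, so we may assume $u=I$. The unipotent radical of $G$ is $U=G\cap N_1$; let $\fu$ be its complex Lie algebra. By (G3), $U$ has a reductive complement. This complement stabilizes a splitting of the flag, so it becomes block diagonal after conjugation by an element of $N_1$. Hence $vHv^{-1}\subseteq G$ for some $v\in N_1$. We show that if such a $v$ exists in $N_r$, then one exists in $N_{r+1}$. This suffices, since $N_n=\{I\}$.

Let $v=I+x$ with $x\in\fn_r$. All congruences are modulo $\fn_{r+1}$. Write $w_i=u_i\,vh_iv^{-1}$ with $u_i\in U$. By (\ref{eq:log}),
$$\log(w_ih_i^{-1})\equiv\log u_i+x-h_ixh_i^{-1}.$$
So the equation $\Phi(I)=0$ gives $(1-R)x\equiv-(1-R)y$, where $y=\sum a_i\log u_i\in\fu$.

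The space $\fu+\fn_{r+1}$ is stable under conjugation by $vHv^{-1}$, and $v$ acts trivially on $\fn_1/\fn_{r+1}$. So this space is stable under $H$, and therefore under $R$. Hence $(1-R)x\equiv z$ for some $z\in\fu$, and necessarily $z\in\fn_r$. Put
$$v'=\exp(-z)\,v\,(I-Rx).$$
Then $v'\equiv I-z+x-Rx\equiv I$. Moreover $v'Hv'^{-1}\subseteq G$, because $\exp(-z)\in G$ and $Rx$ commutes with $H$.
\end{proof}

\begin{lemma}\label{le:solve}
A rational $u\in N_1$ with $\Phi(u)=0$ is computable in polynomial time.
\end{lemma}

\begin{proof}
We construct $u_r=I+x_1+\dots+x_{r-1}$ with $\Phi(u_r)\in\fn_r$, starting from $u_1=I$. Let $x_r$ be the part of weight $r$ of $\Phi(u_r)$. Then $Rx_r=0$. Modulo $\fn_{r+1}$ we have $u_r+x_r\equiv u_r(I+x_r)$, and (\ref{eq:log}) gives
$$\Phi(u_r+x_r)\equiv\Phi(u_r)+(1-R)(Rx_r-x_r)=\Phi(u_r)-x_r\equiv0 .$$
Thus $u=u_n$ is a solution.

It remains to bound the size of the $x_r$. For $X\in\fn_1$, the entries of $\Phi(I+X)$ are polynomials in those of $X$. The inverse and the logarithm are given by series truncated below degree $n$. So there is an integer $D$, with polynomially many bits, which is a common denominator of all the coefficients of these polynomials and bounds the sum of their absolute values. (The algorithm evaluates $\Phi$ by matrix operations and does not expand it.)

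We claim that the entries of $x_r$ have denominator dividing $D^{2r-1}$ and absolute value at most $D^{2r-1}$. A monomial contributing to $x_r$ is a product of entries of matrices $x_{r_1},\dots,x_{r_j}$, where every $r_i<r$ and $\sum r_i\le r$. In each of the cases $j=0$, $j=1$ and $j\ge2$, we get $\sum(2r_i-1)\le2r-2$. The claim follows by induction.
\end{proof}

\begin{proposition}\label{pr:lie}
For every finite $E\subseteq\GL_n(\Q)$, a basis of $\fg$ is computable in polynomial time.
\end{proposition}

\begin{proof}
By Lemmas~\ref{le:levi} and \ref{le:solve} we may assume, after a rational change of basis, that $H\subseteq G$. The matrices $y_e=\log(e\,\pi(e)^{-1})$, for $e\in E$, then lie in $\fg\cap\fn_1$. Compute the $\pi(\Gamma)$-module $Y$ which they generate, and then the Lie algebra $\mathfrak v$ generated by $Y$. Both steps are instances of (E1); the second uses the operators $\ad y$ for $y$ in a basis of $Y$. The set $\exp(\mathfrak v_\C)H$ is a closed subgroup of $G$ containing $E$, so it equals $G$. Hence $\fg=\mathfrak v\oplus\Lie(\pi(\Gamma))$. The second summand is given by Propositions~\ref{pr:semisimple} and \ref{pr:center}.
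\end{proof}

\section{The main results}

We first pass from the Lie algebra to the whole group, and then return to quantum automata.

\subsection{The Zariski closure}

\begin{theorem}\label{th:main}
There is a deterministic polynomial time algorithm which, given a finite set $E\subseteq\GL_n(\Q)$, computes a basis of the Lie algebra of $G=\overline{\langle E\rangle}$ and an existential formula over $\C$ defining $G$.
\end{theorem}

\begin{proof}
The first assertion is Proposition~\ref{pr:lie}. Let $d=\dim\fg$. We define $G^0$ by means of one-parameter subgroups, and then deal with the components.

Decompose each basis element of $\fg$ into its nilpotent and semisimple parts. Write a semisimple part as $Q\diag(\xi)Q^{-1}$. By Lemma~\ref{le:relations}, compute the space $\mathcal R\subseteq\Q^n$ of linear relations between the eigenvalues $\xi_i$, and an integer basis of its orthogonal complement $\mathcal R^\perp$. Note that $\xi$ lies in the complex span of $\mathcal R^\perp$. The diagonal matrices in $Q^{-1}GQ$ form a closed group whose Lie algebra contains $\diag(\xi)$. By (G5), this Lie algebra is defined by equations taken from $\mathcal R$. Hence $Q\diag(a)Q^{-1}\in\fg_\C$ for all $a\in\mathcal R^\perp$. The matrix $Q$ is not computed.

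Let $b$ be the largest bit length occurring in these integer bases. Call $Y\in\fg_\C$ \emph{small} if it is nilpotent, or if $Y=Q\diag(a)Q^{-1}$ for some $Q\in\GL_n(\C)$ and some integers $a_i$ with $|a_i|<2^b$. We have just shown that $\fg_\C$ has a basis $Y_1,\dots,Y_d$ of small elements. In the two cases put, respectively,
$$\chi_Y(t)=\exp(tY)\quad(t\in\C),\qquad \chi_Y(t)=Q\diag(t^{a_1},\dots,t^{a_n})Q^{-1}\quad(t\in\C^\times).$$
Call these matrices \emph{elementary}. They are exponentials of elements of $\fg_\C$, so they lie in $G^0$. They form a set with an existential definition of polynomial size: quantify over $Y$, $Q$, $Q^{-1}$, $t$ and the signs and bits of the $a_i$, and obtain the powers of $t$ by repeated squaring.

The map
\begin{equation}\label{eq:param}
\Psi(t_1,\dots,t_d)=\chi_{Y_1}(t_1)\cdots\chi_{Y_d}(t_d)
\end{equation}
has a differential of rank $d$ at the point where all factors equal $I$. So its image contains a dense Zariski open subset $\mathcal O$ of $G^0$. For every $g\in G^0$ the sets $\mathcal O$ and $g\mathcal O^{-1}$ meet. Therefore $G^0$ is exactly the set of products of $2d$ elementary matrices.

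A \emph{straight-line program} is a sequence in which every term is the identity, a generator, the inverse of an earlier term, or the product of two earlier terms. By the reachability lemma of Babai and Szemer\'edi \cite{BS}, every element of a finite group of order $M$ is reached from any generating set by such a program with at most $(1+\log_2M)^2$ operations. We apply it to $G/G^0$, using Lemma~\ref{le:components}. We obtain a computable, polynomially bounded $r$ such that every component of $G$ contains the last term of a straight-line program $Z_1,\dots,Z_r$ over $E$.

Thus $X\in G$ if and only if there exist a straight-line program $Z_1,\dots,Z_r$ over $E$ and elementary matrices $X_1,\dots,X_{2d}$ such that $X=Z_rX_1\cdots X_{2d}$. This is an existential formula of polynomial size.
\end{proof}

In particular $\dim G$ is computable in polynomial time. This decides whether $\langle E\rangle$ is Zariski dense in any connected algebraic group of known dimension containing it. The theorem also yields the closure in the form considered in \cite{DJK,NPSSW}, as the zero set of polynomials.

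\begin{corollary}\label{cor:equations}
Let $\sigma$ be the size of $E$. Polynomials whose common zeros in $\GL_n(\C)$ form $G$ can be computed in time $2^{\sigma^{O(1)}}$.
\end{corollary}

\begin{proof}
The entries of (\ref{eq:param}) are Laurent polynomials whose exponents are bounded by $\beta=\max(n,2^b)$. Clearing denominators and applying B\'ezout's inequality, we see that $G^0$ has degree at most $(2d\beta)^d$ (read as $1$ if $d=0$). So the closure of $G$ in $\C^{n\times n}$ has degree at most $D=p^{n^2}(2d\beta)^d$. A variety of degree at most $D$ is the zero set of polynomials of degree at most $D$ \cite{Heintz}.

Let $m(x)$ be the vector of all monomials of degree at most $D$ in the entries of $x$. Each generator $e$ induces a linear map $m(x)\mapsto m(ex)$. So (E1), in dimension at most $(D+1)^{n^2}$, computes the span of $m(\langle E\rangle)$. Its annihilator is the space of polynomials of degree at most $D$ vanishing on $G$.
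\end{proof}

Exponential degree is necessary. The $n-1$ matrices $\diag(1,\dots,1,4,\frac12,1,\dots,1)$ generate a dense subgroup of the irreducible hypersurface $\prod x_i^{2^{i-1}}=1$ of the diagonal torus, which has degree $2^n-1$.

\begin{corollary}
Given $E$ and $v,w\in\Q^n$, one can decide in PSPACE whether $w$ lies in the Zariski closure of the orbit $\langle E\rangle v$. Membership in $G$, and inclusion between two such groups, are also in PSPACE.
\end{corollary}

\begin{proof}
The set $Gv$ is constructible, so its Zariski and Euclidean closures coincide. The first question is thus expressed by the sentence $\forall\varepsilon>0\ \exists X\in G:\|Xv-w\|^2<\varepsilon$. Real sentences with a fixed number of quantifier alternations are decidable in PSPACE \cite[Remark 13.10]{BPR}. Membership is an existential sentence, and inclusion is tested on the generators.
\end{proof}

\subsection{Bounded semilinear and linear context-free languages}

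We follow the reduction to groups of \cite{BCD}, paying attention to the size of the formulas. A \emph{bounded semilinear} language is given as a finite union of languages
\begin{equation}\label{eq:bounded}
\{w_1^{n_1}\cdots w_k^{n_k}\mid(n_1,\dots,n_k)\in v_0+\N v_1+\dots+\N v_q\},
\end{equation}
where the vectors $v_t\in\N^k$ may be written in binary. A \emph{linear} language is given by a grammar with set of nonterminals $V$, axiom $S$, and rules $A\to uBv$ or $A\to w$, where $u,v,w\in\Sigma^*$.

We need the usual generators for the loops of a graph. Consider a directed graph with finitely many vertices, whose edges are labeled by orthogonal matrices. Let $K_A$ be the closure of the set of labels of the closed walks at a vertex $A$. For each $B$ in the strongly connected component of $A$, fix a simple path from $A$ to $B$, and let $p_B$ be its label. In particular $p_A=I$.

\begin{lemma}\label{le:walks}
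$K_A$ is the closure of the group generated by the matrices $p_Bxp_C^{-1}$, where $B\xrightarrow{x}C$ runs over the edges of the strongly connected component of $A$.
\end{lemma}

\begin{proof}
The label of a closed walk at $A$ is a telescoping product of these matrices. Conversely, if $y$ labels a path from $C$ to $A$, then $p_Bxp_C^{-1}=(p_Bxy)(p_Cy)^{-1}$ belongs to $K_A$, because $K_A$ is a group.
\end{proof}

\begin{proposition}\label{pr:languages}
Let $L$ be $\Sigma^*$, a bounded semilinear language or a linear language. An existential formula over $\R$ defining $\Cl(\varphi(L))$ is computable in polynomial time.
\end{proposition}

\begin{proof}
For $\Sigma^*$, combine Theorem~\ref{th:main} with (\ref{eq:compact}).

For a language (\ref{eq:bounded}), let $K$ be the closure of the set of powers of $\varphi(w_1)\oplus\dots\oplus\varphi(w_k)$, where $\oplus$ is the block diagonal sum. By compactness, $\Cl(\varphi(L))$ consists of the products
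$$\prod_{i=1}^k\varphi(w_i)^{v_{0,i}}Z_{1,i}^{v_{1,i}}\cdots Z_{q,i}^{v_{q,i}},\qquad Z_{t,1}\oplus\dots\oplus Z_{t,k}\in K\quad(1\le t\le q).$$
This gives the formula.

For a linear grammar, draw an edge from $A$ to $B$ labeled $\varphi(u)\oplus\varphi(v)^T$ for each rule $A\to uBv$. Then $\varphi(L)$ consists of the matrices $X\varphi(w)Y^T$, where $X\oplus Y$ labels a walk from $S$ to some $A$, and $A\to w$ is a rule. Every walk is a simple path with a closed walk inserted at each vertex. Hence $\Cl(\varphi(L))$ is obtained by letting $X\oplus Y$ range over the sets
$$K_{A_0}x_1K_{A_1}\cdots x_rK_{A_r},\qquad S=A_0\xrightarrow{x_1}\cdots\xrightarrow{x_r}A_r=A,\quad r<|V|.$$
Each $K_B$ has a formula of polynomial size, by Lemma~\ref{le:walks} and the first case. We introduce one variable for the index of each $A_i$, and choose each step by a disjunction over the rules. The total size is polynomial.
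\end{proof}

\subsection{The complexity of the intersection problem}

The lower bound adapts the argument of Ouaknine and Worrell \cite{OW} for linear recurrence sequences; see also \cite{SS} on strict inequalities. We first turn polynomials into automata.

\begin{lemma}\label{le:simulate}
Given a rational morphism $\psi:\Sigma^*\to O_m$ and a rational polynomial $f$ of degree at most four in the matrix entries, one can construct in polynomial time a quantum automaton such that, for some $\kappa>0$ and all words $w$,
$$\|s\varphi(w)P\|=\lambda+\kappa f(\psi(w)).$$
\end{lemma}

\begin{proof}
Let $v(w)$ be the row vector formed by $1$ followed by the rows of $\psi(w)$, and let $z(w)=v(w)^{\otimes4}$. Appending a letter to $w$ multiplies $z(w)$ by a rational orthogonal matrix. Let $B$ be the sum of the absolute values of the coefficients of $f$. There is a rational row vector $c$ with $z(w)c^T=B+f(\psi(w))\ge0$.

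If a rational vector has squared norm $q$, appending the coordinate $(q-1)/2$ gives it the rational norm $(q+1)/2$. Add two coordinates on which all letters act trivially. Pad the initial vector $z(\varepsilon)$ in this way in the first of them, and $c$ in the second, putting zero in the other one. Call the resulting vectors $z'$ and $c'$. Take $s=z'/\|z'\|$, and let $P$ be the orthogonal projection onto the line of $c'$. The statement holds with $\kappa=1/(\|z'\|\|c'\|)$ and $\lambda=\kappa B$.
\end{proof}

\begin{lemma}\label{le:tiny}
The maximum on $[0,1]^{r+1}$ of the polynomial
$$h_r(y_0,\dots,y_r)=y_r^2-64\Big((y_0-\tfrac18)^2+\sum_{i<r}(y_{i+1}-y_i^2)^2\Big)$$
is positive and at most $2^{-2^r}$.
\end{lemma}

\begin{proof}
The value at $y_i=8^{-2^i}$ is positive. Suppose $h_r(y)>0$, and put $\eta=y_r/8\in(0,\frac18]$ and $z_i=2y_i$. Then $y_0\le\frac18+\eta$ and $y_{i+1}\le y_i^2+\eta$. So $z_0\le\frac12$ and $z_{i+1}\le\max(z_i^2,4\eta)$. By induction, $z_i\le\max(2^{-2^i},4\eta)$. Since $z_r=16\eta>4\eta$, we obtain $h_r(y)\le z_r\le2^{-2^r}$.
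\end{proof}

One letter is enough to explore a cube. Let $a_j^2+b_j^2$, for $1\le j\le m$, be the first $m$ primes congruent to $1$ modulo $4$; they are polynomially bounded. The numbers $\zeta_j=(a_j+ib_j)/(a_j-ib_j)$ are multiplicatively independent, by unique factorization in $\Z[i]$. Let $\rho_m\in O_{2m}$ be the sum of the corresponding rational plane rotations. By Kronecker's theorem, the points
\begin{equation}\label{eq:dense}
\big(\tfrac12(1+\mathrm{Re}\,\zeta_j^t)\big)_{1\le j\le m},\qquad t\in\N,
\end{equation}
are dense in $[0,1]^m$. Their coordinates are affine functions of the entries of $\rho_m^t$.

Recall that the threshold is \emph{isolated on} $L$ if it is not in the closure of $\{\|s\varphi(w)P\|\mid w\in L\}$.

\begin{theorem}\label{th:qfa}
The problem $(L,Q)$ {\sc Intersection} is $\exists\R$-complete for the free monoids, for the bounded semilinear languages and for the linear context-free languages. So is the problem of deciding that the threshold is not isolated on $L$. Both are $\exists\R$-hard already for a one-letter alphabet and $L=\Sigma^*$.
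\end{theorem}

\begin{proof}
By continuity and compactness, the two questions ask for some $X\in\Cl(\varphi(L))$ with $\|sXP\|^2>\lambda^2$, respectively $\|sXP\|^2=\lambda^2$. They are in $\exists\R$ by Proposition~\ref{pr:languages}.

It is $\exists\R$-hard to decide whether a system of equations of the forms $x=1$, $x+y=z$ and $xy=1$ has a solution in $[\frac12,2]^m$ \cite{AAM}. After rescaling and summing squares, this asks whether a polynomial $f\ge0$ of degree at most four has a zero in $[0,1]^m$. If it has none, its minimum on the cube exceeds $2^{-2^r}$, for an explicit $r$ polynomial in the size of $f$ \cite{JPT}. By Lemma~\ref{le:tiny}, $f$ has a zero in the cube if and only if $h_r(y)-f(x)$ is positive somewhere on $[0,1]^{m+r+1}$. By (\ref{eq:dense}) and Lemma~\ref{le:simulate}, this is the nonemptiness of $|\cQ_>|$ for a one-letter automaton constructed in polynomial time. For isolation, apply the same construction to $f$ itself.
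\end{proof}

\section{Arbitrary context-free languages}

We finally show what happens without linearity. The upper bound uses the monoids of contexts of \cite{BCD}, together with ascending chains of groups. Such chains appear in \cite{NPSSW,ANSW} and, for grammars over finite groups, in \cite{LRZ}. The lower bound uses the encoding of Post's problem by rotations from \cite{BJKP}.

\begin{theorem}\label{th:cf}
For languages given by context-free grammars, $(L,Q)$ {\sc Intersection} is NEXP-hard and belongs to EXPSPACE.
\end{theorem}

\begin{proof}
\emph{Lower bound.} Given morphisms $\alpha,\beta:\Delta^*\to\{0,1\}^*$ and $t$ in unary, it is NEXP-hard to decide whether $\alpha(w)=\beta(w)$ for some $w$ with $1\le|w|\le2^t$. Indeed, in the usual reduction to Post's problem \cite{HU}, solutions exist only if the machine accepts, and an accepting computation gives a solution of length polynomial in its own.

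Let $\psi$ map $0$ and $1$ to the rotations of angle $\arccos\frac35$ about two coordinate axes of $\R^3$. This morphism is injective (see \cite{BJKP}). If $\ell$ bounds the lengths of the images of letters under $\alpha$ and $\beta$, then for $|w|\le2^t$ the number $\|\psi\alpha(w)-\psi\beta(w)\|^2$ is either zero or at least $5^{-2\ell2^t}$. Choose $r=O(t+\log\ell)$ with $2^{-2^r}\le5^{-2\ell2^t}$.

Map each $a\in\Delta$ to $\psi\alpha(a)\oplus\psi\beta(a)\oplus I$, and a new letter $c$ to $I\oplus I\oplus\rho_{r+1}$. Apply Lemma~\ref{le:simulate} to the polynomial $h_r(y)-\|X-Y\|^2$, where $X,Y$ are the first two blocks and $y$ is read from the third as in (\ref{eq:dense}). The automaton accepts a word of
$$L=\{wc^j\mid w\in\Delta^*,\ 1\le|w|\le2^t,\ j\ge0\}$$
if and only if the instance has a solution. The language $L$ is generated by the rules $S\to Sc\mid A_t$, $A_{i+1}\to A_i\mid A_iA_i$ for $i<t$, and $A_0\to a$ for $a\in\Delta$.

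\smallskip
\emph{Upper bound.} We construct in exponential time an existential formula for $\Cl(\varphi(L))$, which suffices by \cite{Canny}. Assume that the rules have the forms $A\to BC$ and $A\to w$ with $|w|\le1$, and that every nonterminal $A$ generates a nonempty language $L_A$. Let $x_A$ be the image of a shortest word of $L_A$; it has at most exponential size. Let $D_A$ be the Zariski closure of the group generated by $\varphi(L_A)x_A^{-1}$.

We first find finite sets $E_A$ with $\overline{\langle E_A\rangle}=D_A$. For a rule $A\to BC$, and for $y\in\varphi(L_B)$ and $z\in\varphi(L_C)$, we have
\begin{equation}\label{eq:rule}
yzx_A^{-1}=(yx_B^{-1})\cdot x_B(zx_C^{-1})x_B^{-1}\cdot(x_Bx_Cx_A^{-1}).
\end{equation}
Taking $y=x_B$ or $z=x_C$ shows that $D_A$ contains $D_B$ and $x_BD_Cx_B^{-1}$. Initially let $E_A$ consist of $I$ and of the matrices $x_Bx_Cx_A^{-1}$ and $\varphi(w)x_A^{-1}$ coming from the rules for $A$. In each round, add $E_B\cup x_BE_Cx_B^{-1}$ to $E_A$, simultaneously for all rules $A\to BC$. We always have $E_A\subseteq D_A$.

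A strict increase of $\overline{\langle E_A\rangle}$ raises its dimension or at least doubles its number of components. By Lemma~\ref{le:components}, some round among the first polynomially many changes none of these groups. From then on $\overline{\langle E_A\rangle}=D_A$, by (\ref{eq:rule}) and induction on derivations. The sets $E_A$ obtained have exponential total size.

Now form the graph which has, for each rule $A\to BC$, edges from $A$ to $C$ labeled $y\oplus I$ for $y\in\varphi(L_B)$, and edges from $A$ to $B$ labeled $I\oplus z^T$ for $z\in\varphi(L_C)$. The closed walks at $A$ have the labels $\varphi(u)\oplus\varphi(v)^T$ with $A\stackrel{*}{\Rightarrow}uAv$. In Lemma~\ref{le:walks}, choose paths using only the labels $x_B\oplus I$ and $I\oplus x_C^T$. The generators which come from one family of parallel edges have the form
$$p(y\oplus I)p'^{-1}=p(yx_B^{-1}\oplus I)p^{-1}\cdot p(x_B\oplus I)p'^{-1},$$
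or the symmetric one. So the closed group they generate does not change if $y$ ranges over $E_Bx_B$ in place of $\varphi(L_B)$. Theorem~\ref{th:main} and (\ref{eq:compact}) therefore give a formula for each $K_A$ in exponential time.

Finally, put $\mathcal X_A^0=\emptyset$. Let $\mathcal X_A^{h+1}$ be the set of all $XZY^T$, where $X\oplus Y\in K_A$, and where $Z=\varphi(w)$ for a rule $A\to w$ or $Z\in\mathcal X_B^h\mathcal X_C^h$ for a rule $A\to BC$. These are compact subsets of $\Cl(\varphi(L_A))$. A derivation tree from $A$ with at most $h$ distinct nonterminals has its value in $\mathcal X_A^h$: cut it at a deepest occurrence of $A$ and use induction. Hence $\Cl(\varphi(L))=\mathcal X_S^{|V|}$. Unfolding the recursion gives an existential formula of exponential size.
\end{proof}

In particular, Proposition~\ref{pr:languages} does not extend to all context-free grammars unless $\mathrm{NEXP}=\mathrm{PSPACE}$. We leave two questions open: the exact complexity in Theorem~\ref{th:cf}, and whether membership in $\overline{\langle E\rangle}$ can be decided in polynomial time.

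\end{document}
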